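\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Ha}{{\mathbb H}}
\newcommand{\eps}{\epsilon}
\newcommand{\hy}{\mathfrak{y}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Hybrid bounds for sup-norms of Maass newforms]{Hybrid bounds for sup-norms of Maass newforms and an arithmetic application}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $L^2$-normalized Hecke--Maass newform of squarefree level $N$ and eigenvalue $\lambda$ is $O\big((N\lambda)^\eps(N^{1/4}\lambda^{3/16}+(N\lambda)^{5/24})\big)$, both on modular curves and on compact Shimura curves. For $N\ge\lambda^{1/2}$ this combines the level exponent $1/4$ of Khayutin, Nelson and Steiner with the eigenvalue exponent $3/16$, which Iwaniec and Sarnak obtained only conditionally. We deduce a bound for central values of Rankin--Selberg $L$-functions.
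\end{abstract}

\maketitle

\section{Introduction}

\subsection{Maass forms and their size}
Let $B$ be an indefinite quaternion algebra over $\Q$ of discriminant $D$, let $R\subset B$ be an Eichler order of squarefree level $M$, and put $N=DM$. The group $\Gamma$ of units of norm one in $R$ acts on the upper half plane $\Ha$. The quotient is compact if $D>1$, and for $D=1$ we take $\Gamma=\Gamma_0(N)$. Let $\varphi$ be a cuspidal Hecke--Maass newform on $\Gamma\backslash\Ha$ with eigenvalue $\lambda=\frac14+T^2$ and with norm one for the hyperbolic probability measure. The sup-norm problem asks how large $\|\varphi\|_\infty$ can be in terms of $N$ and $\lambda$. The benchmark is the local bound $N^{1/2}\lambda^{1/4}$.

For fixed level, Iwaniec and Sarnak \cite{IS} proved in 1995 by amplification that
\[
\|\varphi\|_\infty\ll_N\lambda^{\frac5{24}+\eps}.
\]
They remarked that the exponent drops to $\frac3{16}$ if the Hecke eigenvalues of $\varphi$ are not too small on average over short ranges. This hypothesis is unproved. The first saving in the level is due to Blomer and Holowinsky \cite{BH}, and Harcos and Templier \cite{HT} reached the exponent $\frac13$. Templier \cite{Te} united the two aspects in the hybrid bound
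\begin{align}\label{eq:templier}
\|\varphi\|_\infty\ll(N\lambda)^\eps N^{\frac13}\lambda^{\frac5{24}}\qquad(D=1).
\end{align}

By estimating the Petersson norm of a quaternary theta series, Khayutin, Nelson and Steiner \cite[Theorem 1.2]{KNS} obtained for every $D$ that
\begin{align}\label{eq:KNS}
\|\varphi\|_\infty\ll_\lambda N^{\frac14+\eps}.
\end{align}
Their constant grows exponentially with the eigenvalue, and they suggest that a better theta kernel should give $N^{1/4+\eps}\lambda^{1/4+\eps}$. Steiner \cite{St} made the dependence polynomial, but with an exponent larger than $\frac14$. This leaves the problem of keeping the level exponent of \eqref{eq:KNS} while saving a power of $\lambda$.

\subsection{A bound in level and eigenvalue}
We solve this problem in the following form.

\begin{thm}\label{thm:main}
Let $N$, $\varphi$ and $\lambda$ be as above. Then
\[
\|\varphi\|_\infty\ll(N\lambda)^\eps\cdot\begin{cases}
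N^{\frac14}\lambda^{\frac3{16}}&\text{if }N\ge\lambda^{\frac12},\\[2pt]
(N\lambda)^{\frac5{24}}&\text{if }N\le\lambda^{\frac12}.
\end{cases}
\]
The implied constant depends only on $\eps$.
\end{thm}

In particular, $\|\varphi\|_\infty\ll N^{1/4+\eps}\lambda^{5/24+\eps}$ always holds, and the theorem saves a further power as soon as $N$ and $\lambda$ are polynomially related. For example, if $N\asymp T$, we get $T^{5/8+\eps}$ where \eqref{eq:templier} gives $T^{3/4+\eps}$. If one of the two parameters is fixed, we obtain nothing beyond \cite{IS} and \cite{KNS}.

The proof uses neither an amplifier nor a fourth moment. We write $\varphi(z)$ as an average of integrals $F$ of $\varphi$ against narrow wave packets which leave $z$ in all directions. The square $F^2$, taken without absolute value, only involves Maass forms $\psi$ with spectral parameter close to $2T$. Each spectral coefficient contains the factor $L(\frac12,\psi)^{1/2}$, which we split off by Cauchy--Schwarz. What remains is bounded by the norm of the product of a Jacobi theta series with a vector in the representation of $\varphi$ (Lemma \ref{lemma:cusp}). The central values are then averaged against the values of $\psi$ near $z$. This leads to a linear lattice point problem, which becomes easier as $N$ grows (Lemma \ref{lemma:moment}).

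Several ingredients come from earlier work. The factorization of the theta kernel and its combination with the Rallis inner product formula are due to Nelson \cite{Ne1,Ne2}, and Lemma \ref{lemma:cusp} is an archimedean variant of his argument. The special role of the spectrum near $2T$ is familiar from the $L^4$-norm problem, see \cite{BKY,HK}. Wave packets along geodesics were applied to Hecke--Maass forms in \cite{Ma,HH}. The new point is that this part of the spectrum already controls the sup-norm.

\subsection{An application}
The values of $\varphi$ at Heegner points are linked to the twists of $\varphi$ by the theta series $\theta_\chi$ of class group characters.

\begin{cor}\label{cor:RS}
Let $D=1$ and let $\mathfrak d<0$ be a fundamental discriminant such that all primes dividing $N$ split in $\Q(\sqrt{\mathfrak d})$. Then, summing over the characters of the class group,
\[
\sum_\chi L(\tfrac12,\varphi\times\theta_\chi)\ll(N\lambda|\mathfrak d|)^\eps|\mathfrak d|^{\frac12}\big(N^{\frac12}\lambda^{\frac38}+(N\lambda)^{\frac5{12}}\big).
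\]
\end{cor}

All terms are non-negative. For $N\ge\lambda^{1/2}$ this saves $\lambda^{1/8}$ over the convexity bound for a single term, with no loss in $N$ or $\mathfrak d$.

\textit{Notation and conventions.} The numbers $\eps$ and $A$ are arbitrarily small and arbitrarily large, and they may change from line to line. Implied constants never depend on $B$, $N$ or $\varphi$. A quantity is \emph{negligible} if it is $O(T^{-A})$, uniformly in $N$. We write $d\mu$ for the hyperbolic measure, $d(\cdot,\cdot)$ for the distance and $\Delta$ for the positive Laplacian. Inner products of automorphic forms refer to probability measures. We put $G=\operatorname{PSL}_2(\R)$ and $K=\operatorname{PSO}(2)$. A matrix of positive determinant acts through its image in $G$, and a matrix $\gamma$ of negative determinant acts on $\Ha$ by $z\mapsto\gamma\bar z$.

\section{Hecke theory and theta lifts}

The constant in \eqref{eq:KNS} is bounded for bounded $\lambda$, so we may assume that $T$ is real and sufficiently large. We fix a small $\eta>0$, on which implied constants may depend, take $\eps$ small in terms of $\eta$, and set
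\begin{align}\label{eq:parameters}
L=T^{-\eta}\min\big(1,(N/T)^{\frac13}\big),\qquad w=(L/T)^{\frac12},\qquad\kappa=(TL)^{-\frac12}.
\end{align}
These will be the length, the width and the aperture of our wave packets. They satisfy $w=\kappa L$, $T\kappa w=1$ and $T^{-1/2+\eta/2}\le\kappa\le T^{-1/4}$.

We may assume that $\varphi$ is real-valued. It generates a principal series representation $\pi\subset L^2(\Gamma\backslash G)$ with an orthonormal basis $(\varphi_m)_{m\in\Z}$, where $\varphi_m$ has weight $2m$, $\varphi_0=\varphi$ and $|\varphi_{-m}|=|\varphi_m|$. For a smooth function $\Phi$ with compact support in $\{\xi\in M_2(\R):1\le\det\xi\le5\}$ we put
\[
P_\Phi(g)=\sum_m\overline{\varphi_m(g)}\int\Phi(\xi)\varphi_m(g\xi)\frac{d\xi}{\det\xi}.
\]
This is the diagonal of the kernel of the operator $\int\Phi(\xi)\pi(\xi)(\det\xi)^{-1}d\xi$.

\begin{lemma}\label{lemma:crude}
We have $\|\varphi_m\|_\infty\ll(T+|m|)^{O(1)}\|\varphi\|_\infty$. If $\Phi$ and all its derivatives are negligible, then $P_\Phi\ll T^{-A}\|\varphi\|_\infty^2$.
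\end{lemma}
\begin{proof}
Let $a_r=\operatorname{diag}(e^{r/2},e^{-r/2})$. The $m$-th Fourier coefficient of $k\mapsto\varphi(gka_r)$ is $\langle\pi(a_r)\varphi,\varphi_m\rangle\varphi_m(g)$. The matrix coefficient is a Legendre function. For $e^r\ge(T+|m|)^{10}$ its expansion at infinity reads $e^{-r/2}(\gamma_+e^{iTr}+\gamma_-e^{-iTr}+O(T^{-1}))$ with $|\gamma_\pm|\asymp T^{-1/2}$. Choosing $r$ such that both main terms have the same argument gives the first claim. For the second, integration by parts over $K\times K$ shows that the $(m,n)$ entry of the operator is $\ll T^{-A}(1+|m|+|n|)^{-A}$.
\end{proof}

For $e\mid N$ let $\mathfrak a_e$ be the two-sided ideal of $R$ of norm $e$. The elements of norm $e$ in $\mathfrak a_e$, for all $e\mid N$, make up the Atkin--Lehner extension $\Gamma^*$ of $\Gamma$. The surface $X=\Gamma^*\backslash\Ha$ has volume $N^{1+o(1)}$, and every $|\varphi_m|^2$ is a function on $X$. If $D=1$, then $X$ has a single cusp, and we normalize its Eisenstein series by
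\begin{align}\label{eq:eisenstein}
E_t(z)=\vol(X)^{\frac12}\prod_{p\mid N}(1+p^{\frac12+it})^{-1}\sum_{e\mid N}E(ez,\tfrac12+it),
\end{align}
where $E$ is the Eisenstein series of $\SL_2(\Z)$. For every $n\neq0$ we define $T_nf(z)=|n|^{-1/2}\sum_\gamma f(\gamma z)$, where $\gamma$ runs over the elements of norm $n$ in $R$ modulo $\Gamma$.

An automorphic representation contains at most one line of functions on $X$. Hence the cuspidal part of $L^2(X)$, which for $D>1$ means the complement of the constants, has an orthonormal basis of forms $\psi$ that belong to distinct representations and satisfy $\Delta\psi=(\frac14+t_\psi^2)\psi$ and $T_n\psi=\tau_\psi(n)\psi$ for all $n$. Let $L(s,\psi)$ be the $L$-function of the corresponding newform on $\PGL_2$ and $N_\psi$ its level. Then
\[
Z(s,\psi):=\sum_{n\ge1}\tau_\psi(n)n^{-s}=L(s,\psi)\prod_{p\mid N/N_\psi}(1+p^{\frac12-s}).
\]
Indeed, with $x=p^{-1/2-s}$ the Euler factor is $(1-x)^{-1}$ for $p\mid D$. For $p\mid M$ the decomposition of $R_p$ into Iwahori double cosets gives
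\[
(1-x)^{-1}\big((1-U_px)^{-1}+(1-U_p^*x)^{-1}-1\big),
\]
and one inserts the usual action of $U_p$ on new and old forms.

We write $Z(\psi)=Z(\frac12,\psi)$, which is non-negative by \cite{Guo}. As $D$ has an even number of prime factors, the root number is the parity $\tau_\psi(-1)$. The approximate functional equation \cite[Theorem 5.3]{IK} therefore takes the form
\begin{align}\label{eq:afe}
Z(\psi)=\sum_{n\ne0}\frac{\tau_\psi(n)}{|n|^{1/2}}V\Big(\frac{|n|}{\sqrt N},t_\psi\Big),\qquad
V(y,t)=\int_{(\sigma)}\frac{\gamma(\frac12+s,t)}{\gamma(\frac12,t)}\frac{e^{s^2}y^{-s}}{2\pi is}\,ds,
\end{align}
where $\sigma>0$ and $\gamma(s,t)=\pi^{-s}\Gamma(\frac{s+it}2)\Gamma(\frac{s-it}2)$. In the same way we have $Z(E_t)=2^{\omega(N)}|\zeta(\frac12+it)|^2$, and \eqref{eq:afe} holds for $E_t$ up to polar terms of size $O(N^{1/4+\eps}e^{-t^2/2})$.

We need two facts on theta lifts. Let $\omega$ denote the Weil representation and put $[\SL_2]=\SL_2(\Q)\backslash\SL_2(\A)$. Let $\pi'$ be the cuspidal representation of $\PGL_2(\A)$ attached to $\varphi$. We specify a vector $\varphi'\in\pi'$ by its local Kirillov functions. At $p\nmid N$ we take the normalized spherical function, at $p\mid N$ the indicator function of $\Z_p^\times$, and at infinity a fixed function in $C_c^\infty(\R_{>0})$ which equals one on $[1,5]$.

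\begin{lemma}[Shimizu]\label{lemma:shimizu}
Let $\Theta(h,g)=\sum_{\xi\in B}(\omega(h)(\Phi\otimes1_{\hat R}))(g^{-1}\xi g)$. Then
\[
\int_{[\SL_2]}\Theta(h,g)\overline{\varphi'(h)}\,dh=c\,P_\Phi(g),
\]
where $c$ is independent of $\Phi$ and $g$, and $|c|\gg N^{-1}(NT)^{-\eps}$.
\end{lemma}
\begin{proof}
By Shimizu's theorem, see \cite{Sh}, \cite[\S II.1]{Wal} or \cite[\S 2.2]{Wat}, the theta correspondence for the similitude group of $B$ relates $\pi'$ and $\pi\otimes\pi$. So it suffices to pair the lift of $\varphi'$ with $f_1\otimes f_2$, where $f_1,f_2$ are $\hat R^\times$-invariant. By adjointness this is the inner product of $\varphi'$ with the lift of $f_1\otimes f_2$. Unfolding shows that the latter has the Kirillov function
\[
y\longmapsto|y|\int_{\xi\in B_\A,\ \det\xi=y}(\Phi\otimes1_{\hat R})(\xi)\langle\pi(\xi)f_1,f_2\rangle\,d\xi
\]
up to an absolute constant, with the Tamagawa measure of the norm one group. In this measure the norm one units of $\hat R$ have volume $N^{-1+o(1)}$. By Rankin--Selberg theory the inner product on $\pi'$ is $N^{o(1)}L(1,\Ad\varphi)$ times the product of the Kirillov inner products at infinity and at the primes dividing $N$. At infinity we obtain $\int\Phi(\xi)\langle\pi(\xi)f_1,f_2\rangle(\det\xi)^{-1}d\xi$. The claim follows since $L(1,\Ad\varphi)\gg(NT)^{-\eps}$ by \cite{HL}.
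\end{proof}

Let $B^0$ be the space of elements of trace zero. With respect to $B=\Q\oplus B^0$ we have
\begin{align}\label{eq:split}
1_{\hat R}=\sum_{\nu\in\{0,1/2\}}1_{\nu+\hat\Z}\otimes1_{R_\nu},\qquad R_\nu=\{\xi\in\hat R-\nu:\operatorname{tr}\xi=0\}.
\end{align}
Put $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $J_z=gJg^{-1}$ for $z=gi$. The matrices $bJ_z$ with $b>0$ and $z\in\Ha$ fill one half of the cone $\det>0$ in $B^0_\R$. Let $\chi\in C_c^\infty((1,2))$ with $|\chi|\le1$, and let $U_0\in C_c^\infty(\Ha)$ be radial with spherical transform $\hat U_0$. We define $\Phi_3(bJ_z)=\chi(b)U_0(z)$, extended by zero, and
\[
\vartheta_{\psi,\nu}(h)=\int_{\Gamma^*\backslash G}\sum_{\xi\in B^0}(\omega(h)(\Phi_3\otimes1_{R_\nu}))(g^{-1}\xi g)\,\overline{\psi(g)}\,dg.
\]

\begin{lemma}[Rallis]\label{lemma:rallis}
For fixed $\nu$ the functions $\vartheta_{\psi,\nu}$ are pairwise orthogonal, and $\|\vartheta_{\psi,\nu}\|^2\ll N^{-2+\eps}Z(\psi)|\hat U_0(t_\psi)|^2$.
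\end{lemma}
\begin{proof}
We use the Rallis inner product formula \cite[Theorem 6.6]{GT}, cf.\ \cite[\S 3.7.2]{Ne1}. It states that lifts of distinct cuspidal representations are orthogonal and that
\[
\|\vartheta_{\psi,\nu}\|^2\asymp L^{(2N)}(\tfrac12,\psi)\prod_{v\mid2N\infty}\int_{PB_v^\times}\langle g\cdot\phi_v,\phi_v\rangle\overline{\langle g\cdot\psi,\psi\rangle}\,dg.
\]
Here $\phi_v$ is the local Schwartz function, the Euler factors at $2N$ are omitted, and the measures are the self-dual and the local Tamagawa measures.

At infinity the elements of negative determinant interchange the two half cones, and the others contribute $O(|\hat U_0(t_\psi)|^2)$. The factor at $2$ is $O(1)$. For odd $p\mid N$ both $\|\phi_p\|^2$ and the volume of the normalizer of $R_p$ are $\asymp p^{-1}$, so the factor is $O(p^{-2})$ if $p\mid D$. If $p\mid M$, the double cosets of length $\ell$ have measure $O(p^{\ell-1})$. On them $\langle g\cdot\phi_p,\phi_p\rangle=p^{-1-\ell}$, and the known bounds towards the Ramanujan conjecture give $\langle g\cdot\psi,\psi\rangle\ll\min(1,p^{2-\ell/4})$. Hence the factor is again $O(p^{-2})$.
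\end{proof}

\section{A uniform bound for the spectral coefficients}

We fix $\varrho\in C_c^\infty((-1,1))$ which equals one on $[-\frac12,\frac12]$. Let $\kappa'=\kappa T^\eps$, let $\chi$ be as above, and put $\Phi_1(a)=\varrho(a/\kappa')e(ja/2\kappa')$ with $|j|\le T^\eps$. We call the resulting function
\[
Q=\sum_mq_m|\varphi_m|^2,\qquad q_m=\iint\Phi_1(a)\chi(b)\Big(\frac{a+ib}{a-ib}\Big)^m\frac{b^2\,da\,db}{a^2+b^2},
\]
\emph{admissible}. Estimating trivially and integrating by parts in $a$, we find
\begin{align}\label{eq:qm}
q_m\ll\kappa T^\eps,\qquad q_m\ll(T|m|)^{-A}\quad\text{for }|m|>T^\eps/\kappa.
\end{align}
The matrix $a+bJ_z$ is a rotation about $z$, and we may normalize $d\xi$ so that it equals $b^2\,da\,db\,d\mu(z)$ in these coordinates. It follows for every $U\in C_c^\infty(\Ha)$ that
\begin{align}\label{eq:PQ}
P_\Phi(g)=\int_\Ha Q(gz)U(z)\,d\mu(z)\qquad\text{if }\ \Phi(a+bJ_z)=\Phi_1(a)\chi(b)U(z).
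\end{align}

\begin{lemma}\label{lemma:jacobi}
The theta series $\theta_\nu(h)=\sum_{a\in\Q}(\omega(h)(\Phi_1\otimes1_{\nu+\hat\Z}))(a)$ satisfies $\|\theta_\nu\varphi'\|^2\ll(NT)^\eps\kappa$.
\end{lemma}
\begin{proof}
Every $h\in[\SL_2]$ has a representative $n(x)\operatorname{diag}(y^{1/2},y^{-1/2})k$ with $k\in\operatorname{SO}(2)\SL_2(\hat\Z)$ and $x+iy$ in the standard fundamental domain. We put $\operatorname{ht}(h)=y$. The function $\Phi_1/\sqrt{\kappa'}$ arises from $\varrho$ by a diagonal matrix $h_0\in\SL_2(\R)$ followed by an element of the real Heisenberg group. Since $\SL_2(\R)$ normalizes this group, reducing $hh_0$ gives
\[
|\theta_\nu(h)|\ll\sqrt{\kappa'}\,y^{\frac14}\sup_{a_0\in\R}\sum_{a\in\frac14\Z}(1+\sqrt y\,|a+a_0|)^{-2}\ll\sqrt{\kappa'}\operatorname{ht}(hh_0)^{\frac14}.
\]
It remains to show that $I=\int\operatorname{ht}(h)^{1/2}|\varphi'(hh_0^{-1})|^2dh\ll(NT)^\eps$.

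Let $W_k=\prod_vW_{k,v}$ be the Kirillov function of the translate of $\varphi'$ by $kh_0^{-1}$. By Parseval's identity,
\[
I\ll\int_k\int_{1/2}^\infty\sum_{r\in\Q^\times}|W_k(ry)|^2\,y^{-\frac12}\,d^\times y\,dk.
\]
For $v\mid N\infty$ the norm of $W_{k,v}$ is independent of $k$ and $h_0$, hence $O(1)$. Write $r=\pm nl$, where $n$ is a positive integer coprime to $N$ and $l\in\Q_{>0}$ is composed of primes dividing $N$. Averaging $k$ over the diagonal torus replaces $|W_{k,p}(r)|^2$ by its mean over $r(\Z_p^\times)^2$, which is at most four times its mean over $l\Z_p^\times$. Let $\beta_k(l)$ be the product of the latter means over $p\mid N$, so that $\sum_l\beta_k(l)=1$. With the Hecke eigenvalues $\lambda_\varphi(n)$ and $Y=ry$ we get
\[
I\ll N^\eps\int_k\sum_l\beta_k(l)\int_{\R^\times}|W_{k,\infty}(Y)|^2\Big(\frac l{|Y|}\Big)^{\frac12}\sum_{n\le2|Y|/l}\frac{\lambda_\varphi(n)^2}{\sqrt n}\,d^\times Y\,dk.
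\]
The claim follows from Iwaniec's bound $\sum_{n\le x}\lambda_\varphi(n)^2\ll x(NT)^\eps$, see \cite{Iw}.
\end{proof}

\begin{lemma}\label{lemma:cusp}
Let $Q$ be admissible. For any finitely supported sequence $c_\psi$ we have
\[
\Big|\sum_\psi c_\psi\langle Q,\psi\rangle\Big|^2\ll(NT)^\eps\kappa\sum_\psi|c_\psi|^2Z(\psi).
\]
\end{lemma}
\begin{proof}
Choose $U_0$ such that $\hat U_0(t_\psi)\ne0$ whenever $c_\psi\ne0$, and let $\Phi=\Phi_1\otimes\Phi_3$. By \eqref{eq:PQ} we have $\langle P_\Phi,\psi\rangle=\hat U_0(t_\psi)\langle Q,\psi\rangle$. We integrate the identity of Lemma \ref{lemma:shimizu} against $\bar\psi$ and factor the theta kernel by \eqref{eq:split}. This gives
\[
c\sum_\psi c_\psi\langle Q,\psi\rangle=\sum_\nu\int_{[\SL_2]}\theta_\nu(h)\overline{\varphi'(h)}\sum_\psi\frac{c_\psi\vartheta_{\psi,\nu}(h)}{\hat U_0(t_\psi)}\,dh.
\]
Now apply Cauchy--Schwarz together with Lemmas \ref{lemma:rallis} and \ref{lemma:jacobi}.
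\end{proof}

The continuous spectrum is treated directly.

\begin{lemma}\label{lemma:eis}
Let $D=1$ and let $Q$ be admissible. Then $\langle Q,E_t\rangle\ll N^\eps(T+|t|)^{O(1)}$, and every continuous function $c(t)$ satisfies
\[
\Big|\int_{T\le|t|\le3T}c(t)\langle Q,E_t\rangle\,dt\Big|^2\ll(NT)^\eps\kappa\int_\R|c(t)|^2Z(E_t)\,dt.
\]
\end{lemma}
\begin{proof}
By symmetry let $t\ge0$, and put $b_m=\langle|\varphi_m|^2,E_t\rangle$. Unfolding gives
\[
b_m\ll(N(T+t))^\eps N^{-\frac12}\big|\zeta(\tfrac12+it)L(\tfrac12+it,\Ad\varphi)I_m(t)\big|,
\]
where $I_m(t)=\int|W_m(y)|^2|y|^{-1/2-it}d^\times y$ and $W_m$ is the archimedean Kirillov function of weight $2m$ and norm one. Trivially $I_m(t)\ll(T+|m|)^{O(1)}$. Since $\Ad\varphi$ has conductor $N^2$, the convexity bound yields the first claim.

Now let $T\le t\le3T$. The Mellin transform of $K_{iT}^2$ and Stirling's formula show that
\[
I_0(t)\ll T^{-\frac34}(1+|t-2T|)^{-\frac14}e^{-\frac\pi2(t-2T)_+}.
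\]
With $\lambda_m=\lambda+m(m+1)$, the raising and lowering operators give
\[
-\Delta|\varphi_m|^2=\lambda_m(|\varphi_{m+1}|^2-|\varphi_m|^2)+\lambda_{m-1}(|\varphi_{m-1}|^2-|\varphi_m|^2).
\]
Put $\rho=(\frac14+t^2)/\lambda$. Then $b_1=(1-\rho/2)b_0$, and for $m\ge1$ we have
\[
b_{m+1}-(2-\rho)b_m+b_{m-1}\ll m^2T^{-2}(|b_m|+|b_{m-1}|).
\]
The characteristic roots of the left hand side have modulus at most $e^\delta$ with $\delta\ll((t-2T)_+/T)^{1/2}$. By variation of constants,
\[
e^{-m\delta}|b_m|\le|b_0|+O\big(m^4T^{-2}\max_{0\le k<m}e^{-k\delta}|b_k|\big).
\]
For $|m|\le T^\eps/\kappa$ we have $m^4T^{-2}=o(1)$, and hence $b_m\ll|b_0|\exp(O(\sqrt{(t-2T)_+}))$. The decay of $I_0$ absorbs this factor. Using \eqref{eq:qm}, we conclude that
\[
|\langle Q,E_t\rangle|^2\ll(NT)^\eps Z(E_t)\frac{|L(\frac12+it,\Ad\varphi)|^2}{NT^{3/2}(1+|t-2T|)^{1/2}}.
\]
If $1+|t-2T|\asymp Y$, the approximate functional equation of this $L$-function has length $NTY^{1/2}$. Its coefficients are $O((NT)^\eps)$ in mean square by \cite{Li}. By the mean value theorem \cite[Theorem 9.1]{IK}, the integral of $|L(\frac12+it,\Ad\varphi)|^2$ over this range is $\ll(NT)^{1+\eps}Y^{1/2}$. So the fraction above has integral $\ll(NT)^\eps T^{-1/2}$. As $T^{-1/2}\le\kappa$, Cauchy--Schwarz completes the proof.
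\end{proof}

\section{Wave packets and their squares}

We call a function \emph{inert} if it is supported in a ball of radius $O(T^\eps)$ about the origin and its derivatives of order $j\ge0$ are $O_j(T^{(j+1)\eps})$. A \emph{packet of frequency} $\tau$ is a function
\[
u(x+iy)=y^{i\tau}\mathcal A\Big(\frac xw,\frac{\log y}L\Big)\qquad\text{with }\mathcal A\text{ inert}.
\]
Only $\tau=\pm T,\pm2T$ will occur. Put $H=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $S=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. For a real matrix $\xi=\xi_0+\xi_1H+\xi_2S+\xi_3J$ we write
\[
\alpha=\xi_0+i\xi_3,\qquad\beta=\xi_1+i\xi_2,\qquad\|\xi\|=\max(|\alpha|,|\beta|).
\]
Then $\det\xi=|\alpha|^2-|\beta|^2$, and $\min(|\alpha|,|\beta|)=\|\xi\|\tanh\frac12d(\xi i,i)$ if $\det\xi\ne0$.

\begin{lemma}\label{lemma:correlation}
Let $u_1$ and $u_2$ be packets of frequency $\tau$ and $\pm\tau$. The function
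\[
f_{u_1,u_2}(\xi)=\int_\Ha u_1(\xi z)u_2(z)\,d\mu(z),\qquad\det\xi=1,
\]
is $O(T^\eps Lw)$ and vanishes unless $|\beta|\ll T^\eps L$. Together with all its derivatives, it is negligible unless
\begin{align*}
|\Re\alpha|\le T^\eps\kappa,\quad|\Re\beta|\le T^\eps w&\qquad\text{for the sign }+,\\
|\Im\alpha|\le T^\eps\kappa,\quad|\Im\beta|\le T^\eps w&\qquad\text{for the sign }-.
\end{align*}
\end{lemma}
\begin{proof}
The first assertion is clear. The matrices $H,S,J$ act on $\Ha$ by the vector fields
\[
2x\partial_x+2y\partial_y,\qquad(1-x^2+y^2)\partial_x-2xy\partial_y,\qquad(1+x^2-y^2)\partial_x+2xy\partial_y.
\]
Since $Tw=L/w=\kappa^{-1}$, the operators $L(H-2i\tau)$, $wS$ and $\kappa J$ preserve the packets of frequency $\tau$. We let an arbitrary matrix act through its traceless part. Differentiating $f_{u_1,u_2}$ at $\xi$ in the direction of a matrix $Y$ in two ways, we obtain
\[
f_{(Y\xi^{-1})u_1,u_2}(\xi)+f_{u_1,(\xi^{-1}Y)u_2}(\xi)=0.
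\]
Here $\xi^{-1}=\xi_0-\xi_1H-\xi_2S-\xi_3J$, and $H,S,J$ anticommute with $HS=J$, $HJ=S$ and $JS=H$. We isolate the terms with the factor $2i\tau$ and use $|\beta|\ll T^\eps L$.

For the sign $+$, the choices $Y=H$ and $Y=1$ express $Tw\xi_0f_{u_1,u_2}(\xi)$ and $T\kappa\xi_1f_{u_1,u_2}(\xi)$ as sums of $O(1)$ terms $f_{u_1',u_2'}(\xi)$, with packets $u_1',u_2'$ of the same frequencies and coefficients $O(T^\eps)$. For the sign $-$, the choices $Y=S$ and $Y=J$ do the same for $Tw\xi_3f_{u_1,u_2}(\xi)$ and $T\kappa\xi_2f_{u_1,u_2}(\xi)$. Since $T\kappa w=1$, iteration gives the claim for $f_{u_1,u_2}$. Each derivative is $O(T)$ times a function of the same kind.
\end{proof}

The next lemma passes from frequency $T$ to frequency $2T$.

\begin{lemma}\label{lemma:square}
Let $u$ be a packet of frequency $T$ and $F(g)=\int_\Ha\varphi(gz)u(z)\,d\mu(z)$. There are $O(T^\eps)$ admissible functions $Q_j$ and packets $u_j$ of frequency $2T$ such that, for all $g\in G$,
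\[
F(g)^2=Lw\sum_j\int_\Ha Q_j(gz)u_j(z)\,d\mu(z)+O(T^{-A}\|\varphi\|_\infty^2).
\]
\end{lemma}
\begin{proof}
We regard $u$ as a right $K$-invariant function on $G$ and put $f=f_{u,u}$. Then $\pi(f)=\pi(u)\pi(\bar u)^*$. As $\varphi$ is real, this is the operator $v\mapsto\langle v,\bar F\rangle F$, and the diagonal of its kernel is $F^2$. Extend $f$ to positive determinants by homogeneity of degree zero. For a suitable fixed $\chi_0\in C_c^\infty((2,3))$ we then have $F^2=\frac12P_{\Phi_0}$ with $\Phi_0(\xi)=f(\xi)\chi_0(\det\xi)$.

By Lemmas \ref{lemma:crude} and \ref{lemma:correlation}, we may smoothly restrict $\Phi_0$ to the matrices $\pm(a+bJ_z)$ with
\[
|a|\le\kappa'/2,\qquad|x|\ll T^\eps w,\qquad|\log y|\ll T^\eps L,
\]
where $z=x+iy$ and $b$ lies in a fixed compact subinterval of $(1,2)$. Both signs contribute equally. Let $\Phi$ be the part with the sign $+$.

Put $r=a/b$. A change of variables gives
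\[
f(a+bJ_z)=\int_\Ha u(x+y\zeta')u(x+y\zeta)\,d\mu(\zeta),\qquad\zeta'=\frac{r\zeta+1}{r-\zeta}.
\]
Here $\zeta=\zeta_1+i\zeta_2$ is restricted to $|\zeta_1|\ll T^\eps w$ and $|\log\zeta_2|\ll T^\eps L$. We compute
\[
\Re\zeta'=\frac{r(1-|\zeta|^2)-(1-r^2)\zeta_1}{|r-\zeta|^2},\qquad
\Im\zeta'\,\Im\zeta-1=\frac{r^2(\zeta_2^2-1)+2r\zeta_1-\zeta_1^2}{|r-\zeta|^2}.
\]
Recall that $\kappa L=w$ and $w^2\le\kappa^2L=\kappa w=T^{-1}$. Hence $w^{-1}\Re\zeta'$ and $T\log(\Im\zeta'\,\Im\zeta)$ satisfy the derivative bounds of an inert function of $r/\kappa$, $\zeta_1/w$ and $L^{-1}\log\zeta_2$. It follows that
\[
\Phi(a+bJ_z)=Lw\,y^{2iT}\mathcal A\Big(\frac a\kappa,b,\frac xw,\frac{\log y}L\Big)\qquad\text{with }\mathcal A\text{ inert}.
\]
We expand this into a Fourier series in $(a,b)\in[-\kappa',\kappa']\times[1,2]$ and multiply by $\varrho(a/\kappa')$ and by a fixed cutoff in $b$. The coefficients are $Lw$ times packets of frequency $2T$. By Lemma \ref{lemma:crude} we may drop the terms with an index larger than $T^\eps$. To each of the others we apply \eqref{eq:PQ}.
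\end{proof}

\section{Estimates for a weighted first moment}

In this section we fix $g\in G$ and put $z_0=gi$. If $D>1$, we set $\hy=1$. If $D=1$, we assume that $y_0=\Im z_0$ is maximal in the $\Gamma^*$-orbit of $z_0$ and set $\hy=\max(1,\sqrt Ny_0)$. For $e\mid N$ we consider the lattice $\Lambda_e=e^{-1/2}g^{-1}\mathfrak a_eg$ in $M_2(\R)$.

\begin{lemma}\label{lemma:count}
For $Y\ge1$ and $0<\delta\le1$ we have
\[
\#\{\xi\in\Lambda_e:\|\xi\|\le Y,\ \min(|\alpha|,|\beta|)\le\delta Y\}\ll Y^2(1+\delta\hy)^2+\frac{\delta^2Y^4}N.
\]
\end{lemma}
\begin{proof}
The determinant is integral on $\Lambda_e$, so $\|\xi\|\ge1$ if $\det\xi\ne0$. If $\xi$ has rank one, then $D=1$ and $|\alpha|=|\beta|$. Since $X$ has one cusp, there are $\gamma_1,\gamma_2\in\Gamma^*$, scaled to determinant one, such that $\gamma_1g\xi g^{-1}\gamma_2^{-1}=\left(\begin{smallmatrix}0&b\\0&0\end{smallmatrix}\right)$. This matrix lies in $e_1^{-1/2}\mathfrak a_{e_1}$ for some $e_1\mid N$. Hence $|b|\ge N^{-1/2}$ and
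\[
\|\xi\|\asymp|b|(\Im\gamma_1z_0\,\Im\gamma_2z_0)^{-\frac12}\ge\hy^{-1}.
\]

By symmetry it suffices to consider the body $|\alpha|\le1$, $|\beta|\le\delta$. Let $\mu_1\le\dots\le\mu_4$ be its successive minima and put $C=1+\delta\hy$. By the above, $\mu_1\gg C^{-1}$. The covolume of $\Lambda_e$ is $\asymp N$, so $\mu_1\mu_2\mu_3\mu_4\asymp N\delta^{-2}$ by Minkowski's second theorem. The dual of $\Lambda_e$ for the norm form is $N^{-1/2}\Lambda_{N/e}$, and the dual norm is $\asymp|\alpha|+\delta|\beta|$. Thus the first dual minimum is $\gg N^{-1/2}\min(\delta,\hy^{-1})$, and transference gives $\mu_4\ll\sqrt NC/\delta$. The number of lattice points is therefore
\[
\ll\prod_{i=1}^4\Big(1+\frac Y{\mu_i}\Big)\ll Y^2C^2+\frac{\delta CY^3}{\sqrt N}+\frac{\delta^2Y^4}N,
\]
and the middle term is the geometric mean of the other two.
\end{proof}

Let $u$ be a packet of frequency $2T$ and let $v$ be a measurable function on $K$ with $|v|\le1$. For a function $\psi$ on $X$ we put
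\begin{align}\label{eq:U}
U(z)=\int_Kv(k)u(k^{-1}z)\,dk,\qquad\psi(U)=\int_\Ha\psi(gz)U(z)\,d\mu(z).
\end{align}
From now on we assume that
\begin{align}\label{eq:height}
\hy\le(TL)^{\frac14}.
\end{align}
The operator $\mathcal D=(\frac14+4T^2)^{-1}\Delta-1$ maps $u$ to $\kappa^2$ times a packet of frequency $2T$, since $w^{-2}=T/L=\kappa^2T^2$. If $D=1$, each point $ez_0$ with $e\mid N$ has height at most $Ny_0\le\sqrt N\hy$ on the modular surface. So \eqref{eq:eisenstein} and repeated application of $\mathcal D$ give
\begin{align}\label{eq:EU}
E_t(U)\ll N^{\frac14+\eps}\cdot\begin{cases}T^{O(1)}&\text{if }T\le|t|\le3T,\\(T+|t|)^{-A}&\text{otherwise.}\end{cases}
\end{align}

\begin{lemma}\label{lemma:moment}
With the integral omitted if $D>1$, we have
\[
\mathcal M:=\sum_\psi Z(\psi)|\psi(U)|^2+\frac1{4\pi}\int_\R Z(E_t)|E_t(U)|^2dt\ll(NT)^\eps Nw^2.
\]
\end{lemma}
\begin{proof}
We insert \eqref{eq:afe}. By \eqref{eq:EU} the polar terms contribute $O(N^{3/4+\eps}T^{-A})$. We may add the constant function to the spectral sum because $V(y,\frac i2)=0$. Let $V_n$ be the spectral multiplier $V(|n|/\sqrt N,t)$ on $\Ha$. The pre-trace formula gives
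\begin{align}\label{eq:pretrace}
\mathcal M=\frac{\vol(X)}2\sum_{e\mid N}\sum_{\substack{\xi\in\Lambda_e\\n=\det\xi\ne0}}\frac1{|n|}\int_\Ha(V_nU)(\xi z)\overline{U(z)}\,d\mu(z)+O(NT^{-A}).
\end{align}
Let $\rho=(\frac14+t^2)/(\frac14+4T^2)-1$ be the symbol of $\mathcal D$. For a large fixed integer $\ell$ we write the Taylor expansion of $V$ at $\rho=0$ as
\[
V(y,t)=\sum_{j<\ell}c_j(y)\rho^j+\rho^\ell(2+\rho)\,r(y,t).
\]
Let $2\eps\le\sigma\le4$. By Stirling's formula $c_j(y)\ll(T/y)^\sigma$. Moreover, $r(y,\cdot)$ is even and holomorphic for $|\Im t|\le\frac12+\sigma-\eps$, where it is $\ll(T/y)^\sigma(1+|t|/T)^{-4}$.

We first dispose of the remainder. By Selberg's inversion formula, the kernel of $r(y,\cdot)$ at distance $d$ is $\ll T^7y^{-\sigma}e^{-(1+\sigma-\eps)d}$. It is applied to $\mathcal D^\ell(2+\mathcal D)U$, which has bounded support and is $O(T^{-A})$ for large $\ell$. Since $e^{d(\xi i,i)}\asymp\|\xi\|^2/|n|$, the remainder contributes
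\[
\ll T^{-A}\|\xi\|^{-2+2\eps}\big(\sqrt N/\|\xi\|^2\big)^\sigma
\]
to the term of $\xi$ in \eqref{eq:pretrace}. We take $\sigma=2\eps$ for $\|\xi\|^2\le\sqrt N$ and $\sigma=4$ otherwise. By Lemma \ref{lemma:count} with $\delta=1$, the sum over $\xi$ is $O(N^\eps T^{-A})$.

Each $U_j=\mathcal D^jU$ is again of the form \eqref{eq:U}. If $k_1,k_2$ run over $K$, the arguments of the coordinates $\alpha,\beta$ of $k_1\xi k_2$ are independent and uniformly distributed modulo $\pi$. Hence Lemma \ref{lemma:correlation} with the sign $-$ yields
\[
\int_\Ha U_j(\xi z)\overline{U(z)}\,d\mu(z)\ll T^\eps Lw\cdot\kappa\cdot\frac w{w+d(\xi i,i)},
\]
and the integral vanishes unless $d(\xi i,i)\ll T^\eps L$. This also holds for $\det\xi<0$, because $z\mapsto-\bar z$ preserves packets. Note that $Lw\kappa=w^2$.

We split the sum dyadically according to $|n|\asymp Y^2$ and $w+d(\xi i,i)\asymp\delta$, where $w\le\delta\ll T^\eps L$. By Lemma \ref{lemma:count}, such a range contributes
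\[
\ll T^\eps w^2\,\frac w\delta\Big((1+\delta\hy)^2+\frac{\delta^2Y^2}N\Big)\Big(\frac{\sqrt NT}{Y^2}\Big)^\sigma.
\]
Taking $\sigma=2\eps$ for $Y^2\le\sqrt NT$ and $\sigma=4$ otherwise, we arrive at
\[
\mathcal M\ll(NT)^\eps Nw^2\Big(1+wL\hy^2+\frac{wLT}{\sqrt N}\Big).
\]
By \eqref{eq:height} the second term in the bracket is at most $L^2$. The third equals $(TL^3/N)^{1/2}$, which is at most one by \eqref{eq:parameters}.
\end{proof}

We can now combine the three preceding sections.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We claim that every $z_0\in\Ha$ satisfies
\begin{align}\label{eq:goal}
|\varphi(z_0)|^2\ll(NT)^\eps N^{\frac12}T^{\frac34}L^{-\frac14}+T^{-A}\|\varphi\|_\infty^2.
\end{align}
As $|\varphi|$ is $\Gamma^*$-invariant, we may take $z_0=gi$ as at the beginning of this section. If \eqref{eq:height} fails, then $D=1$ and $y_0>(TL)^{1/4}N^{-1/2}$. In this case \eqref{eq:goal} follows from the Fourier expansion, which gives $|\varphi(z_0)|^2\ll(NT)^\eps(T/y_0+T^{1/3})$, see \cite[\S 3]{Te}. So we assume \eqref{eq:height}.

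Let $u$ be the packet of frequency $T$ with a fixed non-zero amplitude $\mathcal A\ge0$ supported in $[-c_0,c_0]\times[1,2]$, where $c_0$ is a small constant. On its support we have $d=d(z,i)=\log y+O(c_0^2/T)$, and the spherical function satisfies
\[
P_{-\frac12+iT}(\cosh d)=\Big(\frac2{\pi T\sinh d}\Big)^{\frac12}\Big(\cos\big(Td-\tfrac\pi4\big)+O(\kappa^2)\Big).
\]
We multiply this by $u$ and integrate. One exponential in the cosine cancels the phase of $u$ up to $O(c_0^2)$. The other contributes a relative error $O(c_0^2+\kappa^2)$, by partial integration in $y$. Thus the integral $c_u$ satisfies $|c_u|\gg Lw\kappa=w^2$.

With $F$ as in Lemma \ref{lemma:square}, the mean value property gives $\int_KF(gk)\,dk=c_u\varphi(z_0)$. Choose $v$ with $|v|=1$ such that $v(k)F(gk)^2=|F(gk)|^2$. By Cauchy--Schwarz and Lemma \ref{lemma:square},
\[
w^4|\varphi(z_0)|^2\ll\int_Kv(k)F(gk)^2\,dk=Lw\sum_jQ_j(U_j)+O(T^{-A}\|\varphi\|_\infty^2),
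\]
where $U_j$ is now formed from $u_j$ and $v$ as in \eqref{eq:U}. We drop the index $j$ and expand $Q$ spectrally:
\[
Q(U)=\langle Q,1\rangle\int_\Ha U\,d\mu+\sum_\psi\langle Q,\psi\rangle\psi(U)+\frac1{4\pi}\int_\R\langle Q,E_t\rangle E_t(U)\,dt.
\]
The first term is negligible, since $\langle Q,1\rangle\ll T^\eps$ and the packet oscillates. By Lemma \ref{lemma:eis} and \eqref{eq:EU}, the range $|t|\notin[T,3T]$ contributes $O(N^{1/4+\eps}T^{-A})$. For the rest, Lemmas \ref{lemma:cusp}, \ref{lemma:eis} and \ref{lemma:moment} give the bound
\[
(NT)^\eps(\kappa\mathcal M)^{\frac12}\ll(NT)^\eps(\kappa N)^{\frac12}w.
\]
Since $Lw^{-2}\kappa^{1/2}=T^{3/4}L^{-1/4}$, this proves \eqref{eq:goal}.

We take the supremum over $z_0$. As $T$ is large, the last term of \eqref{eq:goal} is absorbed by the left hand side. Inserting \eqref{eq:parameters}, we obtain
\[
\|\varphi\|_\infty^2\ll(NT)^\eps T^{\frac\eta4}\big(N^{\frac12}T^{\frac34}+N^{\frac5{12}}T^{\frac56}\big).
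\]
Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\section{The application}

Let $\mathfrak d$ be as in Corollary \ref{cor:RS}, let $h(\mathfrak d)$ be the class number, and let $z_{\mathfrak c}$ run through one class group orbit of Heegner points of discriminant $\mathfrak d$ on $\Gamma_0(N)\backslash\Ha$. In our normalization, Waldspurger's formula \cite{Wal} in the explicit form of Zhang \cite{Zh} states that
\[
\Big|\sum_{\mathfrak c}\chi(\mathfrak c)\varphi(z_{\mathfrak c})\Big|^2=C\,|\mathfrak d|^{\frac12}\,\frac{L(\frac12,\varphi\times\theta_\chi)}{L(1,\Ad\varphi)},\qquad N^{-\eps}\ll C\ll N^\eps.
\]
Summed over $\chi$, the left hand side is at most $h(\mathfrak d)^2\|\varphi\|_\infty^2$ by orthogonality. We have $h(\mathfrak d)\ll|\mathfrak d|^{1/2+\eps}$, and $L(1,\Ad\varphi)\ll(N\lambda)^\eps$ by \cite{Iw}. Hence Corollary \ref{cor:RS} follows from Theorem \ref{thm:main}.

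\begin{thebibliography}{99}

\bibitem{BH}
V.~Blomer and R.~Holowinsky, \emph{Bounding sup-norms of cusp forms of large level}, Invent. Math. \textbf{179} (2010), 645--681.

\bibitem{BKY}
V.~Blomer, R.~Khan, and M.~Young, \emph{Distribution of mass of holomorphic cusp forms}, Duke Math. J. \textbf{162} (2013), 2609--2644.

\bibitem{GT}
W.~T. Gan and S.~Takeda, \emph{On the regularized Siegel--Weil formula (the second term identity) and non-vanishing of theta lifts from orthogonal groups}, J. Reine Angew. Math. \textbf{659} (2011), 175--244.

\bibitem{Guo}
J.~Guo, \emph{On the positivity of the central critical values of automorphic $L$-functions for $\mathrm{GL}(2)$}, Duke Math. J. \textbf{83} (1996), 157--190.

\bibitem{HT}
G.~Harcos and N.~Templier, \emph{On the sup-norm of Maass cusp forms of large level. III}, Math. Ann. \textbf{356} (2013), 209--216.

\bibitem{HL}
J.~Hoffstein and P.~Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. \textbf{140} (1994), 161--181.

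\bibitem{HH}
J.~Hou and X.~Huang, \emph{$L^q$-norm bounds for arithmetic eigenfunctions via microlocal Kakeya--Nikodym estimate}, arXiv:2602.05697.

\bibitem{HK}
P.~Humphries and R.~Khan, \emph{$L^p$-norm bounds for automorphic forms via spectral reciprocity}, arXiv:2208.05613.

\bibitem{Iw}
H.~Iwaniec, \emph{Small eigenvalues of Laplacian for $\Gamma_0(N)$}, Acta Arith. \textbf{56} (1990), 65--82.

\bibitem{IK}
H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Colloquium Publications, vol.~53, American Mathematical Society, 2004.

\bibitem{IS}
H.~Iwaniec and P.~Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. \textbf{141} (1995), 301--320.

\bibitem{KNS}
I.~Khayutin, P.~D. Nelson, and R.~S. Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem II}, arXiv:2207.12351.

\bibitem{Li}
X.~Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010), no.~4, 727--755.

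\bibitem{Ma}
S.~Marshall, \emph{Geodesic restrictions of arithmetic eigenfunctions}, Duke Math. J. \textbf{165} (2016), 463--508.

\bibitem{Ne1}
P.~D. Nelson, \emph{Quantum variance on quaternion algebras, II}, arXiv:1702.02669.

\bibitem{Ne2}
P.~D. Nelson, \emph{Bounds for twisted symmetric square $L$-functions via half-integral weight periods}, arXiv:1912.06004.

\bibitem{Sh}
H.~Shimizu, \emph{Theta series and automorphic forms on $\mathrm{GL}_2$}, J. Math. Soc. Japan \textbf{24} (1972), 638--683.

\bibitem{St}
R.~S. Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem III}, arXiv:2311.16255.

\bibitem{Te}
N.~Templier, \emph{Hybrid sup-norm bounds for Hecke--Maass cusp forms}, J. Eur. Math. Soc. \textbf{17} (2015), 2069--2082.

\bibitem{Wal}
J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985), 173--242.

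\bibitem{Wat}
T.~C. Watson, \emph{Rankin triple products and quantum chaos}, arXiv:0810.0425.

\bibitem{Zh}
S.-W. Zhang, \emph{Gross--Zagier formula for $\mathrm{GL}(2)$. II}, Heegner points and Rankin $L$-series, MSRI Publications, vol.~49, Cambridge University Press, 2004, pp.~191--214.

\end{thebibliography}
\end{document}
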